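\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\bB}{\mathbf{B}}

\title{Domination without Directed Triangles\\ via Nash Welfare and Market Clearing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many vertices are needed to dominate a digraph that has no directed triangle and has independence number at most $\alpha$. Gy\'arf\'as, Simonyi, and T\'oth showed that $\alpha\cdot\alpha!$ vertices suffice, and noted that $3\alpha/2$ can be necessary. Harutyunyan, Le, Newman, and Thomass\'e conjectured that a polynomial in $\alpha$ suffices.

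We show that the answer is quasi-polynomial. Our first result is that $2^{O(\log^2\alpha)}$ vertices always suffice. The proof adapts a method that Munagala, Shen, Wang, and Wang developed for fair committee selection. We treat sets of vertices as voters, build a fractional equilibrium from Nash Welfare optima, and round it repeatedly. The bound extends to partite digraphs, and to covering Gallai-colored graphs by monochromatic components.

Our second result is that $2^{\Omega(\log^2\alpha/\log\log\alpha)}$ vertices can be necessary. This disproves the conjecture, and matches the upper bound up to a $\log\log\alpha$ factor in the exponent. The construction also disproves the Harutyunyan--McDiarmid conjecture on acyclic sets in the case of the directed triangle.
\end{abstract}

\section{Introduction}
Suppose a panel must draw up a shortlist from a large pool of proposals. For some pairs of proposals it has a verdict on which is better, and other pairs are undecided. The panel wants to justify each rejection by naming a shortlisted proposal that beats the rejected one.

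Two things can force the shortlist to be long. The first is indecision: if many proposals are pairwise undecided and nothing beats them, all of them must be listed. The second is inconsistency: even if every pair is decided, random verdicts require a shortlist whose length grows with the pool. Now suppose that both are limited. At most $\alpha$ proposals are pairwise undecided, and no three proposals beat one another in a cycle. It is known that the size of the pool then stops mattering. This leaves a quantitative question.
\begin{quote}
How long must the shortlist be, as a function of $\alpha$?
\end{quote}

\subsection{Domination and the Polynomial Conjecture}
We record the verdicts in a digraph $D$, with an arc $u\to v$ if $u$ beats $v$. Unless stated otherwise, digraphs are finite and have no loops and no directed cycles of length two. A set of vertices is \emph{stable} if it spans no arc, and \emph{acyclic} if it spans no directed cycle. The \emph{independence number} $\alpha(D)$ is the largest size of a stable set. We call $D$ \emph{$C_3$-free} if it has no directed triangle. Transitive triangles are allowed.

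\begin{definition}[Domination]
A set $Q$ of vertices is \emph{dominating} if every vertex outside $Q$ has an in-neighbor in $Q$. The smallest size of such a set is denoted by $\gamma(D)$. We let $f(\alpha)$ be the maximum of $\gamma(D)$ over all $C_3$-free digraphs $D$ with $\alpha(D)\le\alpha$.
\end{definition}

Gy\'arf\'as, Simonyi, and T\'oth~\cite{GST} proved that $f(\alpha)$ is finite, and in fact at most $\alpha\cdot\alpha!$. They also observed that disjoint directed pentagons give $f(\alpha)\ge 3\alpha/2$ for even $\alpha$. We know of no later improvement to the order of either bound. Harutyunyan, Le, Newman, and Thomass\'e proposed the following.

\begin{conjecture}[\cite{HLNTdom}]\label{conj}
There is an integer $\ell$ such that $f(\alpha)\le\alpha^{\ell}$ for all $\alpha$.
\end{conjecture}

\subsection{Our Results}
Throughout, $\log$ is to base $2$. In Section~\ref{sec:upper}, we replace the factorial bound by a quasi-polynomial one.

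\begin{theorem}[Upper Bound]\label{thm:upper}
For every $\alpha\ge1$,
\[
f(\alpha)\le 100\,(4\alpha)^{3\lceil\log(\alpha+1)\rceil+4}=2^{(3+o(1))\log^2\alpha}.
\]
\end{theorem}

The original motivation in~\cite{GST} came from \emph{Gallai colorings}, which are edge colorings of a graph, with any number of colors, in which no triangle has three different colors. Section~\ref{sec:partite} extends Theorem~\ref{thm:upper} to partite digraphs and deduces the following improvement of the factorial-type bound in~\cite{GST}.

\begin{theorem}[Gallai Colorings]\label{thm:gallai}
The vertices of a Gallai-colored graph with independence number $\alpha\ge2$ can be covered by $2^{O(\log^2\alpha)}$ monochromatic components.
\end{theorem}

\paragraph{Lower Bounds.} In Section~\ref{sec:lower}, we show that Theorem~\ref{thm:upper} is close to optimal.

\begin{theorem}[Domination Lower Bound]\label{thm:lower}
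There is a constant $c>0$ such that $f(\alpha)\ge 2^{c\log^2\alpha/\log\log\alpha}$ for all large $\alpha$. In particular, Conjecture~\ref{conj} is false.
\end{theorem}

Together, the two bounds give $\log f(\alpha)=(\log\alpha)^{2-o(1)}$. We do not close the remaining $\log\log\alpha$ gap. Theorem~\ref{thm:lower} is derived from a statement about acyclic sets.

\begin{theorem}[Acyclic Set Lower Bound]\label{thm:acyclic}
There is a constant $c>0$ such that for all large $\alpha$, some $C_3$-free digraph on at least $2^{c\log^2\alpha/\log\log\alpha}$ vertices has no acyclic set of size $\alpha$.
\end{theorem}

This refutes two further conjectures discussed in~\cite{HLNTcol}. The first, due to Harutyunyan and McDiarmid, says that for every digraph $F$, an $n$-vertex digraph with no induced copy of $F$ has an acyclic set of size $n^{\Omega(1)}$. Theorem~\ref{thm:acyclic} shows that this fails for the directed triangle. The second says that a $C_3$-free digraph $D$ can be partitioned into $\alpha(D)^{O(1)}$ acyclic sets. It fails because stable sets are acyclic, so the digraphs of Theorem~\ref{thm:acyclic} have independence number less than $\alpha$.

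\subsection{Technical Contributions}
Our upper bound follows the scheme that Munagala, Shen, Wang, and Wang~\cite{MSWW} used to approximate the core in committee selection. They compute a fractional solution by Nash Welfare or by a market equilibrium, and use its optimality conditions to control every possible deviation. They then round it without looking at the individual voters, so that most voters are satisfied, and repeat on what remains. A digraph comes with no voters, so the main step for us is to find the right ones.

\paragraph{Fractional Solution.} We assume that $\gamma(D)$ is large and look for a large stable set. Consider a sequence of vertices, each of which is undominated by the earlier ones. Such a sequence has no forward arcs. To exclude backward arcs as well, we want its vertices to lie in prescribed \emph{blocks} $B_1,\dots,B_t$, with no arc from a later block to an earlier one. Every distribution on a $C_3$-free digraph admits such blocks of substantial mass. However, the blocks are neighborhoods, so any fixed block may be wiped out by the first vertex we choose.

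We therefore use many systems of blocks at once, and regard each block as a voter who wants one of her vertices to be chosen. For any weights on these voters, Nash Welfare gives a \emph{persistent} lottery: after any small set of vertices is chosen, the undominated vertices can still give most voters almost the same utility. The lottery depends on the voters, and the voters depend on the lottery. A fixed point argument makes the two consistent.

\paragraph{Rounding.} We sample from the undominated vertices in $t$ rounds. Each round satisfies almost all voters. Hence some system of blocks has its $r$th block hit in round $r$ for every $r$, and this gives the stable set.

\paragraph{Lower Bound.} The lower bound is a separate construction and uses no market. Its vertices are random strings, compared through a sparse bipartite digraph of high girth. We then blow up each vertex, using digraphs of large girth in which every small set has a common in-neighbor. This turns the number of vertices into the domination number, and bounds the independence number by the size of the largest acyclic set.

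\subsection{Related Work}
\paragraph{Domination in Digraphs.} The fractional domination number of any digraph is at most $2\alpha(D)$~\cite{HLNTdom}. Rounding fractional dominating sets gives bounds for majority tournaments~\cite{ABKKW}, and for tournaments that are unions of few quasi-orders~\cite{BLT}. These arguments use bounded VC-dimension and transitivity, respectively, and $C_3$-free digraphs have neither. Colinot and Newman~\cite{CN} relate domination to elections and to the fractional dichromatic number. For $C_3$-free digraphs, the dichromatic number is bounded by a factorial-type function of $\alpha$~\cite{HLNTcol}.

\paragraph{Nash Welfare and Markets.} The smoothed objective $\sum\ln(1+u)$ was used for public goods by Fain, Munagala, and Shah~\cite{FMS}. The iterative rounding in~\cite{MSWW} builds on Jiang, Munagala, and Wang~\cite{JMW}. Song, Nguyen, and Lin~\cite{SNL} round an ordinal Lindahl equilibrium to obtain small Condorcet winning sets. In those settings the voters are part of the input, while ours are produced by the equilibrium. Our construction of a persistent lottery is an energy increment argument, close in spirit to the dimension-free Helly theorem of~\cite{ABMT}.

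\paragraph{Ramsey Theory.} Repeatedly splitting a set into two parts with a restricted pattern between them is the classical argument of Erd\H{o}s and Hajnal~\cite{EH}. Comparing strings at their first point of difference goes back to the stepping-up lemma~\cite{EHR}. Our gadget comes from Erd\H{o}s's deletion method~\cite{Erdos}, and our union bound over short descriptions follows the idea of Kleitman and Winston~\cite{KW}. The digraphs used in the blow-up are due to Anbalagan, Huang, Lovett, Norin, Vetta, and Wu~\cite{AHLNVW}, who derived them from a theorem of Haight~\cite{Haight}.

\section{Model and Preliminaries}
Let $D$ have vertex set $V$. We write $N^+(v)$ and $N^-(v)$ for the out- and in-neighborhoods of $v$, and use square brackets when $v$ itself is included. For $Q\subseteq V$, the set of \emph{undominated} vertices is
\[
U(Q):=V\setminus\bigcup_{v\in Q}N^+[v].
\]
Note that $U(Q\cup Q')=U(Q)\cap U(Q')$, and that $U(Q)\neq\varnothing$ whenever $|Q|<\gamma(D)$.

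A \emph{lottery} is a probability distribution $\mu$ on $V$. We write $\mu(B)$ for the mass of a set $B$, and $\Delta(X)$ for the set of distributions supported in a finite set $X$. We use two standard results.

\begin{lemma}[Motzkin and Straus~\cite{MS}]\label{lem:ms}
Consider an undirected graph on a set $X$ with independence number at most $\alpha$, and weights $\mu:X\to\mathbb{R}_{\ge0}$. The sum of $\mu(u)\mu(v)$ over all ordered pairs $(u,v)$ that are equal or adjacent is at least $\mu(X)^2/\alpha$.
\end{lemma}

\begin{lemma}[Kakutani~\cite{Kakutani}]\label{lem:kak}
Let $P\subseteq\mathbb{R}^d$ be non-empty, compact, and convex. Suppose that $F$ assigns to each $p\in P$ a non-empty convex set $F(p)\subseteq P$, and that $F$ has a closed graph. Then $p\in F(p)$ for some $p$.
\end{lemma}

\section{A Quasi-Polynomial Bound for Domination}\label{sec:upper}
Fix a $C_3$-free digraph $D$ with $\alpha(D)\le\alpha$. Set
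\[
h=\lceil\log(\alpha+1)\rceil,\qquad t=2^h,\qquad \eps=(4\alpha)^{-h},
\]
so that $\alpha<t\le2\alpha$. Further, set
\begin{equation}\label{eq:params}
\eta=\frac{\eps^2}{16t^2},\qquad m=\left\lceil\frac{2}{\eps}\ln(4t^2)\right\rceil,\qquad \ell=tm,\qquad K=\left\lceil\frac{24}{\eta}\right\rceil.
\end{equation}
We assume throughout this section that
\begin{equation}\label{eq:hard}
\gamma(D)>K\ell,
\end{equation}
and derive a contradiction by finding a stable set of size $t$.

\subsection{First Observations}
The next lemma is the only place where we use that $D$ is $C_3$-free.

\begin{lemma}[Splitting]\label{lem:split}
Let $\mu$ be a lottery, and let $X\subseteq V$ have $\mu(X)>0$. There are sets $A,B\subseteq X$, each of mass at least $\mu(X)/(4\alpha)$, with no arc from $B$ to $A$.
\end{lemma}
\begin{proof}
Let $c=\mu(X)/(4\alpha)$, and let $Y$ be the set of $v\in X$ with $\mu(N^+[v]\cap X)<c$. If $\mu(Y)>0$, then Lemma~\ref{lem:ms}, applied to the underlying graph on $Y$, gives
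\[
\frac{\mu(Y)^2}{\alpha}\le 2\sum_{v\in Y}\mu(v)\,\mu(N^+[v]\cap Y)<2c\,\mu(Y).
\]
Hence $\mu(Y)<\mu(X)/2$. The same bound holds with in-neighborhoods in place of out-neighborhoods. So there is $v\in X$ for which both $A=N^-[v]\cap X$ and $B=N^+[v]\cap X$ have mass at least $c$. An arc from $B$ to $A$ would close a directed cycle of length at most three through $v$.
\end{proof}

\begin{definition}[Blockade]
A \emph{blockade} is a sequence $\bB=(B_1,\dots,B_t)$ of subsets of $V$, not necessarily disjoint, with no arc from $B_j$ to $B_i$ for any $i<j$. It is \emph{funded} by a lottery $\mu$ if $\mu(B_i)\ge\eps$ for all $i$.
\end{definition}

\begin{lemma}\label{lem:fund}
Every lottery funds some blockade.
\end{lemma}
\begin{proof}
Start with the sequence $(V)$. In each of $h$ steps, replace every term $X$ by the two consecutive terms $A,B$ from Lemma~\ref{lem:split}. A step doubles the length, creates no arc from a later term to an earlier one, and reduces the smallest mass by a factor of at most $4\alpha$.
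\end{proof}

\subsection{The Fractional Equilibrium}
We now set up an election whose candidates are the vertices of $D$. A \emph{voter} is a subset $B\subseteq V$, and her utility for a lottery $\mu$ is $\mu(B)$. An \emph{electorate} is a probability distribution $w$ on voters. For two lotteries, we write
\[
d_w(\mu,\mu'):=\sum_{B\subseteq V}w(B)\,\bigl(\mu(B)-\mu'(B)\bigr)^2.
\]

\begin{definition}[Persistent Lottery]
A lottery $\mu$ is \emph{persistent} for $w$ if for every $Q\subseteq V$ with $|Q|\le\ell$, there is $\mu'\in\Delta(U(Q))$ with $d_w(\mu,\mu')\le\eta$.
\end{definition}

\subsubsection{Nash Welfare}
Define the Nash Welfare of a lottery by
\[
\NW(\mu):=\sum_{B\subseteq V}w(B)\ln\bigl(1+\mu(B)\bigr)\in[0,\ln2].
\]

\begin{lemma}\label{lem:persistent}
Every electorate has a persistent lottery.
\end{lemma}
\begin{proof}
For $|Q|\le K\ell$, let $\Phi(Q)$ be the maximum of $\NW$ over $\Delta(U(Q))$. This is well defined by~\eqref{eq:hard}. Start with $Q_0=\varnothing$. While there is a set $Q$ with $|Q|\le\ell$ and $\Phi(Q_0\cup Q)<\Phi(Q_0)-\eta/32$, replace $Q_0$ by $Q_0\cup Q$. Since $\Phi\in[0,\ln2]$, the number of steps never exceeds $32\ln2/\eta\le K-1$. So all sets considered have size at most $K\ell$, and the process stops.

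Let $\mu$ attain $\Phi(Q_0)$ for the final set $Q_0$. Given $Q$ with $|Q|\le\ell$, let $\mu'$ attain $\Phi(Q_0\cup Q)$. Then $\mu'\in\Delta(U(Q))$, and we claim that $d_w(\mu,\mu')\le\eta$. Put
\[
z_B=\frac{1+\mu'(B)}{1+\mu(B)}\in[1/2,2].
\]
The lottery $\mu'$ lies in the convex set $\Delta(U(Q_0))$, over which $\mu$ is optimal. So the derivative of $\NW$ at $\mu$ in the direction $\mu'-\mu$ is not positive, that is,
\[
\sum_B w(B)(z_B-1)\le0.
\]
By Taylor's theorem, $\ln z\le(z-1)-(z-1)^2/8$ for $0<z\le2$. Combining these facts with the stopping rule, we get
\[
-\frac{\eta}{32}\le\NW(\mu')-\NW(\mu)=\sum_Bw(B)\ln z_B\le-\frac18\sum_Bw(B)(z_B-1)^2.
\]
Finally, $|\mu'(B)-\mu(B)|\le2|z_B-1|$, so $d_w(\mu,\mu')\le4\cdot\eta/4=\eta$.
\end{proof}

\subsubsection{Market Clearing}
Let $\mathcal{B}$ be the finite set of all blockades. A distribution $\nu\in\Delta(\mathcal{B})$ defines an electorate $w_\nu$ as follows: draw $\bB$ from $\nu$, draw $i\in\{1,\dots,t\}$ uniformly and independently, and output $B_i$.

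\begin{theorem}[Equilibrium]\label{thm:eq}
There are a lottery $\mu$ and a distribution $\nu\in\Delta(\mathcal{B})$ such that:
\begin{enumerate}
\item $\mu$ is persistent for $w_\nu$; and
\item $\mu$ funds every blockade in the support of $\nu$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $F_1(\nu)$ be the set of lotteries that are persistent for $w_\nu$. Let $F_2(\mu)$ be the set of distributions supported on blockades funded by $\mu$. We apply Lemma~\ref{lem:kak} to the map $(\mu,\nu)\mapsto F_1(\nu)\times F_2(\mu)$ on $\Delta(V)\times\Delta(\mathcal{B})$.

The two sets are non-empty by Lemmas~\ref{lem:persistent} and~\ref{lem:fund}. The set $F_2(\mu)$ is a face of a simplex, so it is convex. The set $F_1(\nu)$ is convex because $d_w$ is jointly convex in its two arguments and each $\Delta(U(Q))$ is convex.

For each $Q$ with $|Q|\le\ell$, the minimum of $d_{w_\nu}(\mu,\mu')$ over the compact set $\Delta(U(Q))$ is continuous in $(\mu,\nu)$. Hence $F_1$ has a closed graph. Next, suppose that $\nu_n\in F_2(\mu_n)$ and $(\mu_n,\nu_n)\to(\mu,\nu)$. If $\nu(\bB)>0$, then $\nu_n(\bB)>0$ for all large $n$. So $\mu_n(B_i)\ge\eps$ for all $i$ and all large $n$, and therefore $\mu$ funds $\bB$. Hence $F_2$ has a closed graph as well. A fixed point has both of the stated properties.
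\end{proof}

\subsection{Randomized Rounding and Satisfied Voters}
Fix $(\mu,\nu)$ as in Theorem~\ref{thm:eq}, and let $w=w_\nu$. A set $Q'\subseteq V$ \emph{satisfies} the voter $B$ if $Q'\cap B\neq\varnothing$.

\begin{lemma}\label{lem:round}
For every $Q$ with $|Q|\le\ell$, there is $Q'\subseteq U(Q)$ with $|Q'|\le m$ such that the voters not satisfied by $Q'$ have total weight at most $1/(2t^2)$.
\end{lemma}
\begin{proof}
By persistence, there is $\mu'\in\Delta(U(Q))$ with $d_w(\mu,\mu')\le\eta$. Every voter of positive weight has $\mu(B)\ge\eps$. So by Markov's inequality, the voters with $\mu'(B)<\eps/2$ have total weight at most $4\eta/\eps^2=1/(4t^2)$.

Let $Q'$ consist of $m$ independent samples from $\mu'$. A voter with $\mu'(B)\ge\eps/2$ is unsatisfied with probability at most $e^{-\eps m/2}\le1/(4t^2)$. The expected unsatisfied weight is therefore at most $1/(2t^2)$, and some outcome does at least this well.
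\end{proof}

\subsection{Iterating the Rounding}\label{sec:iterate}
For $r=1,\dots,t$, apply Lemma~\ref{lem:round} with $Q=Q_1\cup\dots\cup Q_{r-1}$, and call the resulting set $Q_r$. This is allowed because $|Q|\le(t-1)m\le\ell$. By the definition of $w$,
\[
\Pr_{\bB\sim\nu}\bigl[Q_r\cap B_r=\varnothing\bigr]\le t\cdot w\bigl(\{B: Q_r\cap B=\varnothing\}\bigr)\le\frac1{2t}.
\]
By a union bound over $r$, there is a blockade $\bB$ that has a vertex $x_r\in Q_r\cap B_r$ for every $r$.

Let $i<j$. Since $x_j\in U(Q_i)$, we have $x_j\neq x_i$, and there is no arc $x_i\to x_j$. Since $\bB$ is a blockade, there is no arc $x_j\to x_i$. Thus $\{x_1,\dots,x_t\}$ is a stable set of size $t>\alpha$, which is a contradiction.

We conclude that~\eqref{eq:hard} is false. From~\eqref{eq:params}, we have $K\le400t^2/\eps^2$ and $m\le4t/\eps$. Using $t\le2\alpha$, we obtain
\begin{equation}\label{eq:final}
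\gamma(D)\le Ktm\le\frac{1600\,t^4}{\eps^3}\le\frac{100\,(4\alpha)^4}{\eps^{3}}.
\end{equation}
Substituting $\eps=(4\alpha)^{-h}$ proves Theorem~\ref{thm:upper}.

\section{Extension to Partite Digraphs}\label{sec:partite}
Suppose now that $V$ is partitioned into stable sets, called \emph{classes}. A collection of classes is \emph{dominating} if every vertex outside their union has an in-neighbor in their union. A stable set is \emph{transversal} if its vertices lie in different classes. These notions are from~\cite{GST}.

\begin{theorem}\label{thm:partite}
If a partite $C_3$-free digraph has no transversal stable set of size greater than $\alpha$, then it is dominated by at most $100\,(6\alpha)^{3\lceil\log(\alpha+1)\rceil+4}$ classes.
\end{theorem}
\begin{proof}
We make three changes to Section~\ref{sec:upper}. We let $\gamma(D)$ be the least number of dominating classes. We let $U(Q)$ be the set of vertices that neither lie in, nor have an in-neighbor in, a class that meets $Q$. We also set $\eps=(6\alpha)^{-h}$. It remains true that $U(Q\cup Q')=U(Q)\cap U(Q')$, and that $U(Q)\ne\varnothing$ for $|Q|<\gamma(D)$.

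We first check that Lemma~\ref{lem:split} holds with $6\alpha$ in place of $4\alpha$. Let $c=\mu(X)/(6\alpha)$. If some class $C$ has $\mu(C\cap X)\ge c$, take $A=B=C\cap X$. Otherwise, let $Y$ be the set of $v\in X$ with $\mu(N^+(v)\cap X)<c$. Join two vertices of $Y$ if they are adjacent in $D$ or share a class. This graph has independence number at most $\alpha$. So if $\mu(Y)>0$, then Lemma~\ref{lem:ms} gives $\mu(Y)^2/\alpha<3c\,\mu(Y)$. Hence $\mu(Y)<\mu(X)/2$, and the same holds for in-neighborhoods. As before, some $v\in X$ lies outside both exceptional sets, and we take $A=N^-(v)\cap X$ and $B=N^+(v)\cap X$.

The proofs of Lemma~\ref{lem:fund}, Lemma~\ref{lem:persistent}, Theorem~\ref{thm:eq}, and Lemma~\ref{lem:round} now apply unchanged. In Section~\ref{sec:iterate}, the condition $x_j\in U(Q_i)$ also puts $x_i$ and $x_j$ in different classes. So the stable set found there is transversal, and~\eqref{eq:final} holds with the new value of $\eps$.
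\end{proof}

The passage to Gallai colorings is due to~\cite{GST}, and we include it for the reader's convenience. A single vertex counts as a monochromatic component.

\begin{proof}[Proof of Theorem~\ref{thm:gallai}]
Fix a vertex $v$, and let $A_i$ be the set of vertices joined to $v$ in color $i$. For $i\ne j$, an edge between $x\in A_i$ and $y\in A_j$ has color $i$ or $j$. Orient it as $x\to y$ if its color is $i$, and as $y\to x$ otherwise. Discard the edges inside each $A_i$.

This gives a partite digraph with classes $A_i$. It is $C_3$-free, since a directed triangle would have three different colors. Its transversal stable sets are independent in the original graph. The component of $v$ in color $i$ contains $A_i$ and all out-neighbors of $A_i$. So by Theorem~\ref{thm:partite}, the vertex $v$ and its neighbors are covered by $2^{O(\log^2\alpha)}$ components. The other vertices induce a graph with independence number at most $\alpha-1$. Repeating the argument at most $\alpha$ times covers all vertices.
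\end{proof}

\section{Lower Bounds}\label{sec:lower}
We first construct large $C_3$-free digraphs whose acyclic sets are all small, and then convert them into digraphs that are hard to dominate.

\subsection{Small Acyclic Sets}
Let $s$ be a sufficiently large integer, and set
\[
M=\lceil s^{0.95}\rceil,\qquad L=\lceil\log^2s\rceil,\qquad k=\left\lfloor\frac{\log s}{\log\log s}\right\rfloor,\qquad n=\left\lfloor (s/M)^k\right\rfloor .
\]
Note that $n\le2^L$ and $\log n=(1/20-o(1))\log^2s/\log\log s$. We will construct a $C_3$-free digraph on $n$ vertices with no acyclic set of size $s^{16}$.

\subsubsection{The Construction}
\begin{lemma}[Gadget]\label{lem:gadget}
There is a bipartite digraph $G$ with two sides of size $s$ such that:
\begin{enumerate}
\item[(G1)] its underlying graph has no cycle of length at most $8$;
\item[(G2)] every vertex has at most $M$ neighbors;
\item[(G3)] for any two sets $Y,Y'$ of size $M$ on opposite sides, there is an arc from $Y$ to $Y'$.
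\end{enumerate}
\end{lemma}
\begin{proof}
Join each pair of vertices on opposite sides independently with probability $p=s^{-0.9}$, and orient each edge independently and uniformly. The expected number of cycles of length at most $8$ is at most $3(sp)^8=3s^{0.8}$. So with probability $1-o(1)$, there are at most $s^{0.9}$ such cycles. Each degree has mean $s^{0.1}$, so Chernoff bounds give (G2) with probability $1-o(1)$.

For fixed $Y,Y'$, the number of arcs from $Y$ to $Y'$ is binomial with mean $M^2p/2\ge s/2$. It is less than $s/4$ with probability at most $e^{-s/16}$. There are at most $2s^{2M}=e^{o(s)}$ choices of $(Y,Y')$, so with probability $1-o(1)$ every choice has at least $s/4$ arcs. Fix an outcome with all these properties, and delete one edge from each cycle of length at most $8$. Since $s^{0.9}<s/4$, property (G3) survives.
\end{proof}

Let $\Sigma$ be the vertex set of $G$, whose elements we call \emph{symbols}. A \emph{string} is an element of $\Sigma^L$, and its coordinates are called \emph{levels}. Two strings $u,v$ \emph{clash} at level $i$ if $G$ has a directed path of length two from $u_i$ to $v_i$, or from $v_i$ to $u_i$. They \emph{split} at level $j$ if $j$ is the first level at which their symbols lie on opposite sides of $G$.

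Draw $n$ strings independently and uniformly at random. They form the vertices of a digraph $H$, where repeated strings count as different vertices. We put an arc $u\to v$ in $H$ exactly when
\begin{enumerate}
\item $u$ and $v$ split at some level $j$;
\item $u_j\to v_j$ is an arc of $G$; and
\item $u$ and $v$ do not clash at any level $i<j$.
\end{enumerate}

\begin{lemma}\label{lem:free}
For every choice of the strings, $H$ has no directed cycle of length at most three.
\end{lemma}
\begin{proof}
There are no loops or cycles of length two, since two strings split at no more than one level and $G$ has no such cycles. Suppose there is a directed triangle, and let $j$ be the first level at which its three symbols are not all on one side. Name its vertices $u\to v\to x\to u$ so that $u_j$ and $v_j$ are on the same side. Then $x$ splits from both $u$ and $v$ at level $j$, so $v_j\to x_j\to u_j$ in $G$. Thus $u$ and $v$ clash at level $j$, and they do not split at or before level $j$. This contradicts $u\to v$.
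\end{proof}

\subsubsection{Traps}
We will show that a large acyclic set contains many strings whose symbols are predictable at many levels. The following definition describes the predictions we use.

\begin{definition}[Trap]
A \emph{trap at level $j$} assigns a set $T(x)\subseteq\Sigma$ to each string $x$, in one of two ways.
\begin{itemize}
\item A \emph{constant trap} is given by a set $T$ of at most $2M$ symbols, and has $T(x)=T$.
\item A \emph{list trap} is given by a list $Z$ of $2M$ strings whose $j$th symbols are distinct and lie on one side. Let $Z(x)$ consist of the members of $Z$ that do not clash with $x$ at any level $i<j$. If $|Z(x)|<M$, then $T(x)=\varnothing$. Otherwise, $T(x)$ is the set of symbols on the other side that have no arc to $\{z_j: z\in Z(x)\}$.
\end{itemize}
The trap \emph{catches} $x$ if $x_j\in T(x)$.
\end{definition}

In both cases, $T(x)$ depends only on $x_1,\dots,x_{j-1}$, and $|T(x)|\le2M$. For list traps, this size bound follows from (G3).

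\begin{lemma}\label{lem:random}
With probability $1-o(1)$, the following two properties hold.
\begin{enumerate}
\item[(P1)] No $s$ vertices of $H$ have their symbols on a common side at each of the $L$ levels.
\item[(P2)] For any $k$ traps at distinct levels, fewer than $s$ vertices of $H$ are caught by all of them.
\end{enumerate}
\end{lemma}
\begin{proof}
A random string follows a prescribed sequence of sides with probability $2^{-L}\le1/n$. Conditioned on its earlier symbols, it is caught by a given trap with probability at most $2M/|\Sigma|=M/s$. So it is caught by $k$ given traps at distinct levels with probability at most $(M/s)^k\le1/n$. For any one of these events, the probability that it holds for at least $s$ vertices is at most $\binom ns n^{-s}\le1/s!$.

There are $2^L$ sequences of sides, and at most $2L(2s)^{2ML}$ traps. The total number of events is therefore $2^{O(kML\log s)}=2^{o(s)}$, and a union bound completes the proof.
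\end{proof}

We fix an outcome that satisfies (P1) and (P2), and let $\lambda=1/(32L^3)$. The next two lemmas produce traps. The first applies when clashes are common, and the second when they are rare.

\begin{lemma}[Many Clashes]\label{lem:many}
Let $X$ be a set of vertices of $H$ in which more than $\lambda|X|^2$ ordered pairs clash at level $i$. Then there is $X'\subseteq X$ with $|X'|\ge\lambda^2|X|/4$ such that some trap at level $i$ catches all of $X'$, and no two members of $X'$ clash at level $i$.
\end{lemma}
\begin{proof}
Let $\pi$ be the distribution of $x_i$ for a uniformly random $x\in X$. In the underlying graph of $G$, let $N(y)$ be the neighborhood of $y$, and let $N_2(a)$ be the set of symbols at distance exactly two from $a$. Put $\rho=\max_y\pi(N(y))$. By assumption, $\lambda\le\sum_b\pi(b)\pi(N_2(b))$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
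\lambda^2\le\sum_b\pi(b)\,\pi(N_2(b))^2=\sum_{a,a'}\pi(a)\pi(a')\,\pi\bigl(N_2(a)\cap N_2(a')\bigr).
\end{equation}

We claim that for $a\ne a'$, the set $N_2(a)\cap N_2(a')$ is contained in $N(y)$ for a single $y$. Suppose first that $a$ and $a'$ have a common neighbor $y$, which is unique by (G1), and let $b\in N_2(a)\cap N_2(a')$. Three paths of length two joining the pairs from $\{a,a',b\}$ have at most six edges in total, so they form a tree by (G1). In a tree, three vertices at pairwise distance two have a common neighbor. Hence $b\in N(y)$. Suppose next that $a$ and $a'$ have no common neighbor. Then each $b\in N_2(a)\cap N_2(a')$ is the midpoint of a path of length four from $a$ to $a'$. By (G1), there is at most one such path, and the claim follows.

By the claim, the terms of~\eqref{eq:cs} with $a\neq a'$ sum to at most $\rho$. The terms with $a=a'$ also sum to at most $\rho$, because $N_2(a)\neq\varnothing$ implies $\pi(a)\le\rho$. So $\rho\ge\lambda^2/2$. Thus there is a symbol $y$ whose out-neighborhood or in-neighborhood in $G$ has mass at least $\lambda^2/4$. Call this set $T$, and let $X'=\{x\in X: x_i\in T\}$.

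By (G2), the set $T$ defines a constant trap. A directed path of length two between two symbols of $T$ cannot pass through $y$, since both are joined to $y$ in the same direction. It would therefore form a $4$-cycle with $y$, contrary to (G1). So no two members of $X'$ clash at level $i$.
\end{proof}

\begin{lemma}[Few Clashes]\label{lem:few}
Let $X$ be a non-empty acyclic set in $H$, and let $j\le L$. Suppose that at each level $i<j$, the symbols of $X$ lie on one side and at most $\lambda|X|^2$ ordered pairs of $X$ clash. Suppose also that at level $j$, each side contains the symbols of at least $|X|/L$ members of $X$. Then there is $X'\subseteq X$ with $|X'|\ge|X|/(4L)$ whose $j$th symbols lie on one side, such that some trap at level $j$ catches all of $X'$.
\end{lemma}
\begin{proof}
Partition $X$ into $X_0$ and $X_1$ according to the side at level $j$. Order $X$ so that all arcs go forward, and take the shortest initial segment that contains at least half of $X_0$ or at least half of $X_1$. Say that it contains at least half of $X_0$. Let $A$ be the part of $X_0$ inside the segment, and let $B$ be the part of $X_1$ outside it. Then $|A|,|B|\ge|X|/(2L)$, and there is no arc from $B$ to $A$.

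As long as possible, remove from $A$ a group of $2M$ vertices with distinct $j$th symbols. The vertices left over use fewer than $2M$ symbols at level $j$, so a constant trap catches them. If they make up at least half of $A$, we take them as $X'$.

Otherwise, the groups cover a set $A'$ with $|A'|\ge|X|/(4L)$. Call a pair \emph{bad} if it clashes at some level $i<j$. The number of bad pairs in $A'\times B$ is at most
\[
L\lambda|X|^2=\frac{|X|^2}{32L^2}\le\frac{|A'||B|}{4}.
\]
So for some group $Z$, at most a quarter of the pairs in $Z\times B$ are bad. Consider the list trap at level $j$ given by $Z$, and let $X'=\{u\in B:|Z(u)|\ge M\}$. By Markov's inequality, $|X'|\ge|B|/2\ge|X|/(4L)$.

Let $u\in X'$ and $z\in Z(u)$. These strings split at level $j$ and do not clash earlier. If $u_j\to z_j$ were an arc of $G$, then $u\to z$ would be an arc of $H$ from $B$ to $A$, which is impossible. Hence $u_j\in T(u)$, and the trap catches $u$.
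\end{proof}

\subsubsection{Analysis}
\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
Let $X^*$ be a non-empty acyclic set in $H$. We shrink it by a process that maintains a non-empty set $X\subseteq X^*$, an index $j$, and two sets of levels $I_{\mathrm{clean}}\subseteq I_{\mathrm{trap}}\subseteq\{1,\dots,j-1\}$. The process has three invariants.
\begin{itemize}
\item At each level $i<j$, the symbols of $X$ lie on one side.
\item At each level in $I_{\mathrm{trap}}$, some trap catches all of $X$.
\item At each level in $I_{\mathrm{clean}}$, no two members of $X$ clash.
\end{itemize}
All three are preserved when $X$ is replaced by a subset. We start with $X=X^*$, $j=1$, and both sets of levels empty. While $j\le L$ and $|I_{\mathrm{trap}}|<k$, we apply the first case below that holds.

\medskip\noindent\textbf{Case (1):} More than $\lambda|X|^2$ ordered pairs of $X$ clash at some level $i<j$. Then $i\notin I_{\mathrm{clean}}$. Replace $X$ by the set from Lemma~\ref{lem:many}, and add $i$ to both $I_{\mathrm{clean}}$ and $I_{\mathrm{trap}}$.

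\medskip\noindent\textbf{Case (2):} At level $j$, one side contains the symbols of fewer than $|X|/L$ members of $X$. Discard these members, and increase $j$ by one.

\medskip\noindent\textbf{Case (3):} Otherwise, Lemma~\ref{lem:few} applies. Replace $X$ by the set it provides, add $j$ to $I_{\mathrm{trap}}$, and increase $j$ by one.

\medskip
Case (1) enlarges $I_{\mathrm{clean}}$ and Case (3) enlarges $I_{\mathrm{trap}}$, so each occurs at most $k$ times. Case (2) occurs at most $L$ times. The process therefore stops. At that point, either $j=L+1$ or $|I_{\mathrm{trap}}|=k$, so $|X|<s$ by (P1) or (P2). On the other hand,
\[
|X|\ge|X^*|\left(\frac{\lambda^2}{4}\right)^k\left(1-\frac1L\right)^L\left(\frac1{4L}\right)^k\ge\frac{|X^*|}{4\,(2^{14}L^7)^k}.
\]
By the choice of $k$ and $L$, we have $(2^{14}L^7)^k=s^{14+o(1)}$. Hence $|X^*|<s^{16}$ for large $s$.

Given a large $\alpha$, take $s=\lfloor\alpha^{1/16}\rfloor$. Then $H$ is $C_3$-free by Lemma~\ref{lem:free}, it has no acyclic set of size $\alpha$, and $\log n=\Omega(\log^2\alpha/\log\log\alpha)$.
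\end{proof}

\subsection{Large Domination Number}
We use the following published result.

\begin{theorem}[Anbalagan et al.~\cite{AHLNVW}]\label{thm:haight}
For all positive integers $g$ and $r$, there is a finite digraph with no directed cycle of length at most $g$, in which every set of at most $r$ vertices has a common in-neighbor.
\end{theorem}

\begin{lemma}[Blow-Up]\label{lem:blow}
Let $H$ be a $C_3$-free digraph on $n\ge2$ vertices with no acyclic set of size $\alpha$. Then there is a $C_3$-free digraph $D$ with $\alpha(D)<\alpha$ and $\gamma(D)\ge n$.
\end{lemma}
\begin{proof}
Take $\Gamma$ from Theorem~\ref{thm:haight} with $g=r=n$. The vertex set of $D$ is $V(H)\times V(\Gamma)$. On each \emph{fiber} $\{u\}\times V(\Gamma)$, we place a transitive tournament. For $u\ne v$, we put an arc $(u,a)\to(v,b)$ exactly when $u\to v$ is an arc of $H$ and $b\to a$ is \emph{not} an arc of $\Gamma$.

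A directed cycle of length at most three in $D$ cannot lie in one fiber. It would therefore project to a directed cycle of length two or three in $H$. So no such cycle exists.

A stable set of $D$ meets each fiber at most once. Suppose that its projection to $H$ contains a directed cycle $u_1\to\dots\to u_q\to u_1$, and let $(u_i,a_i)$ be the corresponding vertices of the stable set. Since $(u_i,a_i)\to(u_{i+1},a_{i+1})$ is not an arc of $D$, we have $a_{i+1}\to a_i$ in $\Gamma$ for all $i$ modulo $q$. This is a closed directed walk of length $q\le n$, and $\Gamma$ has none. So the projection is acyclic, and $\alpha(D)<\alpha$.

Finally, let $Q\subseteq V(D)$ have $|Q|<n$. Then $Q$ misses the fiber of some $v\in V(H)$. Let $b$ be a common in-neighbor in $\Gamma$ of the second coordinates of the members of $Q$. The vertex $(v,b)$ is not in $Q$ and has no in-neighbor in $Q$. Hence $\gamma(D)\ge n$.
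\end{proof}

Applying Lemma~\ref{lem:blow} to the digraph of Theorem~\ref{thm:acyclic} proves Theorem~\ref{thm:lower}.

\section{Conclusions and Open Questions}
We have shown that $\log f(\alpha)$ lies between constant multiples of $\log^2\alpha/\log\log\alpha$ and $\log^2\alpha$. The first open question is which of these, if either, is the right order. Our equilibrium argument loses only a polynomial in $\alpha/\eps$, so finding heavier blockades in Lemma~\ref{lem:fund} would directly improve the upper bound.

Second, our upper bound is proved by contradiction through a fixed point, and we do not know how to find such a dominating set in time polynomial in the size of the digraph. Finally, Theorem~\ref{thm:acyclic} rules out a polynomial bound on the dichromatic number of $C_3$-free digraphs in terms of $\alpha$. Does a quasi-polynomial bound hold there as well?

\end{document}
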